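\documentclass[a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red,urlcolor=red]{hyperref}
\usepackage{cleveref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eu}{\mathfrak{e}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step (#1):}}

\allowdisplaybreaks

\begin{document}
\title[Conformal capacity of linked sets]{The sharp conformal capacity of linked sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{conformal capacity, convex partition, Hopf link, Hopf invariant, linking number, quasiregular, Sobolev}
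\subjclass[2020]{Primary: 30C65. Secondary: 31B15, 46E36, 52A38, 55M20}

\begin{abstract}
We prove that the Hopf link has the least conformal capacity among all pairs of closed curves in $\Sp^3$ with nonzero linking number, and that it is the only minimizer up to M\"obius transformations. For such links, this solves a problem going back to Gehring and confirms a conjecture of Guerra and Prywes.

The result holds in every dimension: among linked cycles of dimensions $k,l\geq 1$ in $\Sp^{k+l+1}$, two orthogonal great spheres are extremal. As applications, we show that the Hopf fibrations minimize the conformal upper gradient energy among maps with nonzero Hopf invariant, and we obtain a sharp distortion bound for quasiregular mappings. The main tool is a pair of convex partitions of the sphere whose centers lie on the two cycles after a common M\"obius transformation.
\end{abstract}

\maketitle\thispagestyle{empty}

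\section{Introduction}\label{sec:intro}

\subsection{Capacity and linking}
Sharp estimates for the conformal energy $\int|df|^n$ usually rest on the isoperimetric inequality. Gehring's symmetrization of rings \cite{Geh61} is the classical example. A recent one is Ikonen's optimal H\"older exponent for quasiregular curves \cite{Iko23}, which uses Almgren's inequality for integral currents \cite{Alm86}. In both cases the extremal objects are round spheres. We solve an extremal problem for the same energy in which the topology rules out round level sets.

For disjoint compact sets $E_0,E_1\subset\Sp^n$, the \emph{conformal capacity} is
\begin{equation*}
    \capa(E_0,E_1)\coloneqq\inf_w\int_{\Sp^n}|\nabla w|^n\,d\mathcal H^n .
\end{equation*}
The infimum is over the \emph{admissible} functions, that is, the smooth $w\colon\Sp^n\to[0,1]$ with $w=0$ near $E_0$ and $w=1$ near $E_1$. Capacity is M\"obius invariant, so it makes no difference whether the sets lie in $\Sp^n$ or in $\R^n$.

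Gehring \cite{Geh71} showed that the capacity of two linked curves in three-space is bounded from below by a positive absolute constant, and the problem of finding the best constant goes back to him. Guerra and Prywes \cite[Conjecture 1.1]{GP23} conjectured that the Hopf link is extremal. They obtained partial results in this direction and related the problem to the branching of quasiregular mappings. We prove the following.

\begin{theorem}\label{thm:curves}
If $C_0,C_1\subset\Sp^3$ are disjoint closed curves with nonzero linking number, then
\begin{equation*}
    \capa(C_0,C_1)\geq\frac{16\pi^3}{\Gamma(1/4)^4}=2.87\ldots
\end{equation*}
Equality holds if and only if a M\"obius transformation takes $C_0$ and $C_1$ onto the great circles $\Sp^3\cap(\R^2\times\{0\})$ and $\Sp^3\cap(\{0\}\times\R^2)$.
\end{theorem}

No regularity is required of the curves. The theorem is the first case of a result in all dimensions. Throughout the paper,
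\begin{equation*}
    k,l\geq1,\qquad n=k+l+1,\qquad N=n-1,
\end{equation*}
and $\Sp^k$ and $\Sp^l$ are the unit spheres of the two factors of $\R^{n+1}=\R^{k+1}\times\R^{l+1}$. We say that disjoint compact sets $E_0,E_1\subset\Sp^n$ are \emph{$(k,l)$-linked} if any two disjoint neighbourhoods of $E_0$ and $E_1$ contain integral cycles, of dimensions $k$ and $l$ respectively, with nonzero linking number. We denote
\begin{equation}\label{eq:constants}
    \mu(\vartheta)\coloneqq\sin^l\vartheta\cos^k\vartheta,\qquad
    T\coloneqq\int_0^{\pi/2}\mu^{-1/N},\qquad
    c_{k,l}\coloneqq\frac{|\Sp^k|\,|\Sp^l|}{T^{N}},
\end{equation}
where $|\cdot|$ is the volume. In terms of the beta function, $T=\frac12B(\frac k{2N},\frac l{2N})$.

\begin{theorem}\label{thm:main}
If $E_0,E_1\subset\Sp^n$ are $(k,l)$-linked, then
\begin{equation*}
    \capa(E_0,E_1)\geq c_{k,l}=\capa(\Sp^k,\Sp^l).
\end{equation*}
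When $E_0$ and $E_1$ are connected, equality holds if and only if a M\"obius transformation takes $(E_0,E_1)$ onto $(\Sp^k,\Sp^l)$.
\end{theorem}

Since $B(\frac14,\frac14)=\Gamma(1/4)^2/\sqrt\pi$, \Cref{thm:curves} is the case $k=l=1$.

\subsection{Energy of Sobolev maps}
Let $M$ be a complete metric space and $f\in W^{1,n}(\Sp^n,M)$ a continuous map. As in \cite{Iko23}, $|df|$ denotes the minimal weak upper gradient of $f$. For Riemannian targets it is the operator norm of the differential. Applying \Cref{thm:main} to a truncation of $\dist(f(\cdot),f(E_0))$ gives
\begin{equation*}
    \int_{\Sp^n}|df|^n\,d\mathcal H^n\geq c_{k,l}\dist(f(E_0),f(E_1))^n
\end{equation*}
for all $(k,l)$-linked sets. A map with nonzero Hopf invariant has linked fibers, and averaging over them yields a sharp bound.

\begin{corollary}\label{cor:hopf}
Let $m\geq2$ and $n=2m-1$. Every continuous $f\in W^{1,n}(\Sp^n,\Sp^m)$ with nonzero Hopf invariant satisfies
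\begin{equation*}
    \int_{\Sp^n}|df|^n\,d\mathcal H^n\geq2^n|\Sp^n|.
\end{equation*}
Equality holds for the Hopf fibrations $\Sp^3\to\Sp^2$, $\Sp^7\to\Sp^4$ and $\Sp^{15}\to\Sp^8$.
\end{corollary}

DeTurck, Gluck and Storm \cite{DGS13} proved that the Hopf fibrations minimize the Lipschitz constant. \Cref{cor:hopf} replaces $\|df\|_\infty$ by the conformally invariant norm. For $m=2$, the stronger problem with the Hilbert--Schmidt norm in place of $|df|$ was raised by Rivi\`ere \cite{Riv98}; we do not address it.

\subsection{Quasiregular mappings}
The inner dilatation $K_I(f)$ of a quasiregular mapping is the least $K$ for which $\det Df\leq K\min_{|v|=1}|Df\,v|^n$ almost everywhere.

\begin{corollary}\label{cor:qr}
If $f\colon\Sp^n\to\Sp^n$ is a nonconstant quasiregular mapping and $E_0,E_1$ are $(k,l)$-linked, then
\begin{equation*}
    K_I(f)\capa(f^{-1}E_0,f^{-1}E_1)\geq c_{k,l}\deg f.
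\end{equation*}
In particular, $K_I(f)\geq\deg f$ if $f^{-1}E_0\subset\Sp^k$ and $f^{-1}E_1\subset\Sp^l$.
\end{corollary}

Equality holds for the winding maps $(re^{i\theta},r'e^{i\theta'})\mapsto(re^{ia\theta},r'e^{ib\theta'})$ of $\Sp^3$, for which both the degree and the inner dilatation are $ab$.

\subsection{Outline of the proof and further observations}
For the standard pair, the sphere is the union of the quarter circles from $\Sp^k$ to $\Sp^l$. Each of them carries the density $\mu$, and the problem is one-dimensional. A general link admits no such decomposition. We therefore split the energy of an admissible function into two parts, according to the values of the function. The first part can be estimated on any geodesic segment that starts from $E_0$ and carries the density $\mu$, wherever the segment ends. The second part is estimated in the same way from $E_1$. The two lower bounds add up to a constant.

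We then construct two unrelated partitions of the sphere into thin convex sets, one with its centers on $E_0$ and the other with its centers on $E_1$. In the limit, each set decomposes into segments of the required kind. The centers can be placed in this way only after a M\"obius transformation, and the linking number shows that one transformation works for both partitions.

The use of thin convex sets with constrained centers comes from Gromov's proof of the waist inequality \cite{Gro03}; see also \cite{Mem11,KV13}. Partitions into a prime number of convex parts, parametrized by a configuration space, are due to Karasev, Hubard and Aronov \cite{KHA14}. The linking number appears as the degree of a M\"obius family in the work of Agol, Marques and Neves on the cross energy of links \cite{AMN16}. Our one-dimensional estimate uses Picone's inequality \cite{AH98}. The new ingredients are the splitting of the energy and the simultaneous centering of two partitions.

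The linking number is essential for the method. We prove nothing about nonsplit links with linking number zero, such as the Whitehead link.

\subsection{Organization of the paper}
\Cref{sec:prelim} collects the analytic and topological facts we use. The energy is split in \Cref{sec:split}, and thin convex sets are studied in \Cref{sec:thin}. We construct the partitions in \Cref{sec:partition} and prove \Cref{thm:main} and its corollaries in \Cref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and capacity}
The closed unit ball of $\R^{n+1}$ is denoted by $\B$. Integrals over subsets of $\Sp^n$ are with respect to $\mathcal H^n$, and integrals in the variable $\vartheta$ are over $(0,\pi/2)$ unless other limits are given. The distance from $\Sp^k$ is distributed on $\Sp^n$ with density $|\Sp^k||\Sp^l|\mu$, so
\begin{equation}\label{eq:volume}
    |\Sp^n|=|\Sp^k|\,|\Sp^l|\int\mu .
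\end{equation}
We denote
\begin{equation*}
    t(\vartheta)\coloneqq\int_0^\vartheta\mu^{-1/N}.
\end{equation*}
This is a homeomorphism $[0,\pi/2]\to[0,T]$ with a $C^1$ inverse.

By truncation and mollification, the capacity does not change if we allow all continuous $w\in W^{1,n}(\Sp^n)$ with $w=0$ on $E_0$ and $w=1$ on $E_1$. The function $T^{-1}t(\dist(\cdot,\Sp^k))$ therefore shows that $\capa(\Sp^k,\Sp^l)\leq c_{k,l}$.

\subsection{Equivariant cohomology}\label{sec:equivariant}
Cohomology has coefficients in the field $\Z/q$, for an odd prime $q$. Let $G$ be a group of odd order permuting a finite set $I$, and let $\R[I]$ be the representation $\{x\in\R^I\colon\sum x_i=0\}$. Its Euler class is denoted by $\eu\in H^{|I|-1}(BG)$. We use the same symbol for its pullback to the quotient of a free $G$-space.

For a closed set $A\subset Y$ and $u\in H^j(Y,Y\setminus A)$, $j\geq1$, Steenrod's external power is a class
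\begin{equation*}
    P(u)\in H_G^{j|I|}(Y^I,Y^I\setminus A^I).
\end{equation*}
It is natural in the pair and restricts to $u\times\dots\times u$ when the action is forgotten; see \cite[Chapter VII]{SE62}. We need three standard properties.
\begin{enumerate}
\item[(P1)] If $\xi$ is an oriented vector bundle over $Y$, then $P$ takes its Thom class and its Euler class to those of $\xi^I$, up to sign.
\item[(P2)] If $\Delta\colon Y\to Y^I$ is the diagonal, then $\Delta^*P(u)$ is the sum of $\pm u\times\eu^j$ and of terms in $H^i(Y,Y\setminus A)\otimes H^*(BG)$ with $i>j$.
\item[(P3)] If $G$ acts freely on a manifold $E$, and $\beta\in H^*(E/G)$ and $u\in H^j(Y)$ are nonzero, then $\beta\smile P(u)\neq0$ in $H^*(E\times_GY^I)$.
\end{enumerate}
Property (P1) is the uniqueness of the Thom class. For (P2), naturality reduces the claim to the $(j-1)$-connected space $K(\Z/q,j)$. There the coefficient of $u$ is detected on the pair $(\R^j,\R^j\setminus\{0\})$, where it is given by (P1). For (P3), take cycles $\zeta$ in $E/G$ and $z$ in $Y$ on which $\beta$ and $u$ do not vanish. The value of the product on the cycle $\zeta\otimes z^{\otimes I}$ is $\pm\beta(\zeta)u(z)^{|I|}$.

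Let $\Conf(d)$ be the space of $q$-tuples of distinct points of $\R^d$, with the cyclic action of $\Z/q$. The following is due to Cohen and Lusk \cite{CL76}; see also \cite{BLZ15}.

\begin{theorem}\label{thm:CL}
For $d\geq2$, the map $H^i(B\Z/q)\to H^i(\Conf(d)/(\Z/q))$ is injective for $i\leq(d-1)(q-1)$.
\end{theorem}

For $G=I=\Z/q$, the class $\eu$ is a nonzero multiple of a power of the polynomial generator of $H^*(B\Z/q)$. Hence $\eu^{d-1}\neq0$ on $\Conf(d)/(\Z/q)$.

\section{Splitting the energy}\label{sec:split}

In this section we abbreviate $s=\sin\vartheta$ and $c=\cos\vartheta$. We define three functions on $[0,\pi/2]$. First,
\begin{equation*}
    a(\vartheta)\coloneqq\kappa\int_\vartheta^{\pi/2}\mu\,(\mu sc)^{1/N}
    \quad\text{and}\quad
    W(\vartheta)\coloneqq\int_0^\vartheta a^{1/n}\mu^{-1/N},
\end{equation*}
where $\kappa>0$ is chosen so that $a(0)=1$. Second, $X$ is determined by
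\begin{equation}\label{eq:X}
    X'=N\kappa\,(sc)^{1/N}
    \quad\text{and}\quad
    \int X\mu=\int a\,\mu^{-1/N}.
\end{equation}
A tilde marks the corresponding functions when $k$ and $l$ are interchanged.

\begin{lemma}\label{lem:sum}
For every $\vartheta\in[0,\pi/2]$, we have $t(\vartheta)+\widetilde t(\frac\pi2-\vartheta)=T$,
\begin{equation*}
    a(\vartheta)+\widetilde a(\tfrac\pi2-\vartheta)=1
    \quad\text{and}\quad
    X(\vartheta)+\widetilde X(\tfrac\pi2-\vartheta)=\frac{T}{\int\mu}.
\end{equation*}
\end{lemma}
\begin{proof}
Since $\widetilde\mu(\frac\pi2-\vartheta)=\mu(\vartheta)$, we have $\widetilde\kappa=\kappa$, and the first two identities follow. The third sum has zero derivative. By \eqref{eq:X}, its integral against $\mu$ is $\int\mu^{-1/N}=T$.
\end{proof}

The weight $a$ was chosen so that $X$ is a concave function of $W^n$.

\begin{lemma}\label{lem:concave}
The function $h\coloneqq X'/(W^n)'$ is positive and strictly decreasing on $(0,\pi/2)$. Moreover,
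\begin{equation}\label{eq:ode}
    a^{N/n}=\mu\,(W')^N
    \quad\text{and}\quad
    (a^{N/n})'=-\mu\,h\,W^N .
\end{equation}
\end{lemma}
\begin{proof}
The definitions give
\begin{equation*}
    h=\frac{N\kappa}{n}\,\frac{(\mu sc)^{1/N}}{a^{1/n}W^N},
\end{equation*}
and \eqref{eq:ode} follows. We write $\mu(\mu sc)^{1/N}=s^ic^j$, where $i>1$ and $j+1=(k+1)n/N$. Using the cosine as the variable of integration, we obtain
\begin{equation*}
    a=\kappa\,c^{j+1}\int_0^1(1-c^2r^2)^{(i-1)/2}r^j\,dr .
\end{equation*}
Thus $a^{1/n}=c^{(k+1)/N}A$ for a positive increasing function $A$. It follows that
\begin{equation*}
    \frac{W'}{(s^{k/N})'}=\frac Nk\,A\,c^{1/N-1}
\end{equation*}
is strictly increasing. Both $W$ and $s^{k/N}$ vanish at zero, so $W/s^{k/N}$ is strictly increasing as well. Finally,
\begin{equation*}
    h=\frac{N\kappa}{n}\cdot s^{(l+1)/N-k}\cdot\frac1A\cdot\Big(\frac{s^{k/N}}{W}\Big)^N .
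\end{equation*}
As $(l+1)/N\leq1\leq k$, no factor increases, and the last one strictly decreases.
\end{proof}

In the next proposition the length $\tau$ and the end value $\alpha(\tau)$ are both arbitrary. The function $D$ is needed only for the case of equality in \Cref{thm:main}.

\begin{proposition}\label{prop:needle}
There is a continuous $D\colon[0,\pi/2]\times[0,\infty)\to[0,1]$, positive on the set
\begin{equation*}
    \mathcal O\coloneqq\{(\alpha,\sigma)\colon0<\alpha<\pi/2,\ \sigma\neq W'(\alpha)\},
\end{equation*}
with the following property. Let $0<\tau\leq\pi/2$, and let $\alpha\colon[0,\tau]\to[0,\pi/2]$ vanish near zero. If $v\coloneqq W\circ\alpha$ is $C^1$ and $\sigma\geq|v'|$ is continuous, then
\begin{equation*}
    \int_0^\tau\big(\sigma^n-X(\alpha)-D(\alpha,\sigma)\big)\mu\,d\vartheta\geq0.
\end{equation*}
\end{proposition}
\begin{proof}
For $\vartheta\in(0,\pi/2)$, $\alpha\in[0,\pi/2]$ and $\sigma\geq0$, let $\zeta=W(\alpha)W'(\vartheta)/W(\vartheta)$ and
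\begin{align*}
    R_1&\coloneqq\sigma^n-n\zeta^N\sigma+N\zeta^n,\\
    R_2&\coloneqq X(\vartheta)-X(\alpha)+h(\vartheta)\big(W(\alpha)^n-W(\vartheta)^n\big).
\end{align*}
By Young's inequality, $R_1\geq0$, with equality only if $\sigma=\zeta$. By \Cref{lem:concave}, $R_2$ vanishes at $\vartheta=\alpha$ and strictly increases as $\vartheta$ moves away from $\alpha$. At $\vartheta=\alpha$ we have $\zeta=W'(\alpha)$. Therefore $\inf_\vartheta(R_1+R_2)$ is nonnegative and is locally bounded away from zero on $\mathcal O$. We choose a continuous $D\leq\min\{1,\inf_\vartheta(R_1+R_2)\}$ that is positive on $\mathcal O$ and zero elsewhere.

Now let $\alpha$ and $\sigma$ be functions as in the claim. With $W$, $h$ and $X$ evaluated at $\vartheta$ unless otherwise indicated,
\begin{equation*}
    \sigma^n-X(\alpha)=R_1+R_2+\big(n\zeta^N\sigma-N\zeta^n-hv^n\big)+\big(hW^n-X\big).
\end{equation*}
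By \eqref{eq:ode} and $\sigma\geq v'$,
\begin{equation*}
    \big(n\zeta^N\sigma-N\zeta^n-hv^n\big)\mu\geq\Big(a^{N/n}\frac{v^n}{W^N}\Big)'.
\end{equation*}
The function differentiated on the right is nonnegative and vanishes near zero. So this term has a nonnegative integral over $(0,\tau)$.

It remains to show that $\int_0^\tau(hW^n-X)\mu\geq0$. The function $hW^n-X$ has derivative $h'W^n\leq0$. Moreover, \eqref{eq:ode}, integration by parts and \eqref{eq:X} give
\begin{equation*}
    \int hW^n\mu=\int a^{N/n}W'=\int a\,\mu^{-1/N}=\int X\mu .
\end{equation*}
A decreasing function with zero $\mu$-integral has nonnegative $\mu$-integrals over all initial intervals. The claim follows.
\end{proof}

\section{Thin convex sets}\label{sec:thin}

A \emph{cell} is a set $K=\Lambda\cap\Sp^n$, where $\Lambda\neq\R^{n+1}$ is a closed convex cone with nonempty interior. The cell is \emph{$(\delta,l)$-thin} if it lies within distance $\delta$ of a linear subspace of dimension $l+2$.

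\subsection{Centers}
Let $\gamma_\epsilon$ be the centered Gaussian density of covariance $\epsilon^2\mathrm{Id}$. We use the same symbol on every Euclidean space. The function $g=\chi_\Lambda*\gamma_\epsilon$ is smooth and positive, and it is log-concave by Pr\'ekopa's theorem \cite{Pre73}.

\begin{lemma}\label{lem:center}
The function $g$ attains its maximum over $\B$ at a single point $b=b_\epsilon(K)$. This point depends continuously on $\chi_K\in L^1(\Sp^n)$. It satisfies $b\in K$, $\langle x,b\rangle\geq0$ for all $x\in K$, and
\begin{equation}\label{eq:equator}
    |\{x\in K\colon\langle x,b\rangle<r\}|\leq2^{n+1}r\,|K|
    \quad\text{for every $r>0$.}
\end{equation}
\end{lemma}
\begin{proof}
If $x\in\Lambda$, then $\Lambda+x\subset\Lambda$, so $\partial_xg\geq0$ everywhere. The inequality is strict if $x$ is an interior point. Hence the maximum points lie on $\Sp^n$. They form a convex set, so there is only one, and continuity follows. At that point $\nabla g$ is a positive multiple of $b$, and so $\langle x,b\rangle\geq0$ on $\Lambda$.

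If $b\notin\Lambda$, the nearest point of $\Lambda$ to $b$ lies in $\B$ and is strictly closer than $b$ to every point of $\Lambda$. It would give a larger value of $g$. Thus $b\in K$.

Finally, let $S=\Lambda\cap\B\cap\{\langle x,b\rangle<r\}$. The translates $S+jrb$, for integers $0\leq j\leq1/r$, are disjoint subsets of $\Lambda\cap2\B$. Comparing volumes gives \eqref{eq:equator}.
\end{proof}

We call $b_\epsilon(K)$ the \emph{$\epsilon$-center} of $K$.

\subsection{From segments to cells}
We say that a pair $(F,b)\in C(\Sp^n)\times\Sp^n$ is \emph{$\mu$-positive} if
\begin{equation}\label{eq:positive}
    \int_0^\tau F(b\cos\vartheta+e\sin\vartheta)\,\mu(\vartheta)\,d\vartheta\geq0
\end{equation}
for every unit vector $e\perp b$ and every $0<\tau\leq\pi/2$. Letting $\tau\to0$ shows that then $F(b)\geq0$.

\begin{proposition}\label{prop:thin}
Let $\mathcal F\subset C(\Sp^n)\times\Sp^n$ be a compact set of $\mu$-positive pairs, and let $\eta>0$. Then there are $\epsilon,\delta>0$ such that
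\begin{equation*}
    \int_KF\geq-\eta|K|
\end{equation*}
whenever $K$ is a $(\delta,l)$-thin cell and $(F,b_\epsilon(K))\in\mathcal F$.
\end{proposition}
\begin{proof}
We may assume that $\mathcal F$ is invariant under orthogonal maps. Suppose that the claim fails. We first let $\delta\to0$ and then $\epsilon\to0$. For a probability measure $\nu$ on $\Sp^n$, let $\widehat\nu$ be the image of $r^n\,dr\,d\nu(x)$ under $(r,x)\mapsto rx$, $r>0$. If $\nu$ is the normalized volume of $K$, then $|K|\widehat\nu$ is the Lebesgue measure on $\Lambda$.

\step{1} Fix $\epsilon$ and take counterexamples with $\delta\to0$. Along a subsequence, the functions, the centers, the subspaces and the normalized volumes of the cells all converge. After an orthogonal change of variables, the limiting subspace is a fixed $V$ of dimension $l+2$ and the limiting center is a fixed $b\in V$.

We obtain $(F_\epsilon,b)\in\mathcal F$ and a probability measure $\nu_\epsilon$ on $\Sp^n\cap V\cap\{\langle x,b\rangle\geq0\}$ with
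\begin{equation}\label{eq:limit}
    \int F_\epsilon\,d\nu_\epsilon\leq-\eta
    \quad\text{and}\quad
    \nu_\epsilon(\{\langle x,b\rangle<r\})\leq2^{n+1}r
    \quad\text{for $r>0$.}
\end{equation}
The function $\widehat\nu_\epsilon*\gamma_\epsilon$ is the pointwise limit of the functions $g/|K|$. So it is log-concave and attains its maximum over $\B$ at $b$. Its restriction to $V$ is a constant multiple of the convolution $f_\epsilon=\widehat\nu_\epsilon*\gamma_\epsilon$ taken within $V$.

Let $V_0=V\cap b^\perp$, a space of dimension $l+1$. The log-concave function $y\mapsto f_\epsilon(b+y)$ on $V_0$ has a critical point at zero, so it does not increase along rays from zero. Integration by parts gives
\begin{equation}\label{eq:contraction}
    \int_{V_0}\big((l+1)\phi+y\cdot\nabla\phi\big)f_\epsilon(b+y)\,dy\geq0
    \quad\text{for $0\leq\phi\in C_c^1(V_0)$.}
\end{equation}

\step{2} Along a sequence $\epsilon\to0$, we have $F_\epsilon\to F$ uniformly and $\nu_\epsilon\to\nu$ weakly. By \eqref{eq:limit}, $\int F\,d\nu\leq-\eta$, and $\nu$ is concentrated on the points $x=b\cos\vartheta+e\sin\vartheta$ with $0\leq\vartheta<\pi/2$ and $e$ a unit vector of $V_0$.

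For $\psi\in C_c(V_0)$, we have $\int_{V_0}\psi(y)f_\epsilon(b+y)\,dy=\int H_\epsilon\,d\nu_\epsilon$, where
\begin{equation*}
    H_\epsilon(x)=\int_0^\infty\gamma_\epsilon(1-r\cos\vartheta)\,(\psi*\gamma_\epsilon)(re\sin\vartheta)\,r^n\,dr .
\end{equation*}
The functions $H_\epsilon$ converge to $\psi(e\tan\vartheta)\cos^{-n-1}\vartheta$ uniformly on the closed hemisphere. Indeed, since $\psi$ has compact support, there is $R$ for which the range $r\geq R$ contributes $o(1)$. If $\cos\vartheta\leq1/(2R)$, so does the range $r\leq R$. Otherwise the first factor is an approximate identity at $r=1/\cos\vartheta$.

We pass to the limit in \eqref{eq:contraction} with $\phi(e\tan\vartheta)=\Psi(\vartheta,e)\tan^{-l-1}\vartheta$. Since $n=k+l+1$, the result is
\begin{equation}\label{eq:monotone}
    \int\frac{\partial_\vartheta\Psi}{\mu}\,d\nu\geq0 .
\end{equation}
This holds for every nonnegative $C^1$ function $\Psi$ with compact support in $\{0<\vartheta<\pi/2\}$. By mollification in $e$, it suffices that $\Psi$ and $\partial_\vartheta\Psi$ are continuous.

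\step{3} Let $\Psi_0(\tau,e)\geq0$ be the integral in \eqref{eq:positive}. For small $r>0$, choose a cutoff $\chi(\vartheta)$ with compact support in $(0,\pi/2)$ that rises from $0$ to $1$ on $[r,2r]$ with $\chi'\leq2/r$, equals $1$ on $[2r,\frac\pi2-r]$, and does not increase afterwards. Near $\vartheta=0$ we have $\Psi_0/\mu\leq C\vartheta$. Hence \eqref{eq:monotone}, applied to $\chi\Psi_0$, gives
\begin{equation*}
    \int\chi F\,d\nu\geq-\int\chi'\,\frac{\Psi_0}{\mu}\,d\nu\geq-4C\,\nu(\{r\leq\vartheta\leq2r\}).
\end{equation*}
Letting $r\to0$ shows that $\int_{\{\vartheta>0\}}F\,d\nu\geq0$. Since $F(b)\geq0$, we conclude that $\int F\,d\nu\geq0$, a contradiction.
\end{proof}

\section{Partitions centered on linked cycles}\label{sec:partition}

A \emph{partition} is a finite family of cells that cover $\Sp^n$ and have disjoint interiors. The goal of this section is the following theorem.

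\begin{theorem}\label{thm:partition}
For every $\varrho>0$, there is a compact set $\mathcal M$ of M\"obius transformations of $\Sp^n$ with the following property. Let $C_0$ and $C_1$ be the supports of polyhedral integral cycles in $\Sp^n$, of dimensions $k$ and $l$, with $\dist(C_0,C_1)\geq\varrho$ and with nonzero linking number. Then, for all $\epsilon_0,\epsilon_1,\delta>0$, there are $\varphi\in\mathcal M$ and two partitions of $\Sp^n$ such that
\begin{enumerate}
\item every cell $K$ of the first partition is $(\delta,l)$-thin and $\varphi(b_{\epsilon_0}(K))\in C_0$;
\item every cell $K$ of the second partition is $(\delta,k)$-thin and $\varphi(b_{\epsilon_1}(K))\in C_1$.
\end{enumerate}
\end{theorem}

\subsection{A space of partitions}
Let $d=l+3$. Observe that $d\leq n+1$ because $k\geq1$. Let $\pi_1,\dots,\pi_J$ be the list of all coordinate projections $\R^{n+1}\to\R^d$. Given $j$, a point $(v_1,\dots,v_q)\in\Conf(d)$ divides $\R^{n+1}$ into the closed convex cones
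\begin{equation}\label{eq:cones}
    \{x\colon\langle\pi_jx,v_i\rangle\geq\langle\pi_jx,v_{i'}\rangle\text{ for all $i'$}\},\qquad i=1,\dots,q.
\end{equation}
Their pairwise intersections lie in hyperplanes.

Consider the rooted $q$-ary tree of depth $J$, and let $I$ be its set of leaves. Let $\mathcal X$ be the product of copies of $\Conf(d)$, one for each vertex that is not a leaf. A point $\xi\in\mathcal X$ assigns a cone to every vertex, as follows. The root receives $\R^{n+1}$. The cone of a vertex of depth $j-1$ is divided among its children by \eqref{eq:cones}, using $\pi_j$ and the configuration at that vertex. For $i\in I$, let $K_i(\xi)$ be the intersection of $\Sp^n$ with the cone of $i$. Its characteristic function depends continuously on $\xi$ in $L^1$.

The $J$-fold wreath product $G$ of $\Z/q$ acts on the tree. It acts freely on $\mathcal X$, and $\xi\mapsto(K_i(\xi))_{i\in I}$ is equivariant. We consider the open invariant set
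\begin{equation*}
    \mathcal P\coloneqq\Big\{\xi\in\mathcal X\colon\frac12<\frac{q^J|K_i(\xi)|}{|\Sp^n|}<2\text{ for all $i\in I$}\Big\}.
\end{equation*}
Every $\xi\in\mathcal P$ defines a partition.

\begin{lemma}\label{lem:euler}
The class $\eu^{l+1}$ is nonzero on $\mathcal P/G$.
\end{lemma}
\begin{proof}
We first show that $\eu^{d-1}\neq0$ on $\mathcal X/G$, by induction on the depth. We use subscripts for the objects attached to the tree of depth $j$. The case $j=1$ follows from \Cref{thm:CL}. Separating the root, we have
\begin{equation*}
    \mathcal X_{j+1}/G_{j+1}=\Conf(d)\times_{\Z/q}(\mathcal X_j/G_j)^q
    \quad\text{and}\quad
    \R[I_{j+1}]=\R[I_1]\oplus\R[I_j]^q .
\end{equation*}
By (P1), $\eu_{j+1}^{d-1}=\pm\eu_1^{d-1}\smile P(\eu_j^{d-1})$, and this is nonzero by (P3).

The map $\xi\mapsto(|K_i(\xi)|-q^{-J}|\Sp^n|)_{i\in I}$ is an equivariant map $\mathcal X\to\R[I]$ whose zero set lies in $\mathcal P$. The class $\eu$ vanishes on the complement of this zero set. If $\eu^{d-2}$ vanished on $\mathcal P/G$, the product $\eu^{d-1}$ would vanish on the union $\mathcal X/G$ of these two open sets. As $d-2=l+1$, the claim follows.
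\end{proof}

\begin{lemma}\label{lem:thinness}
If $q$ is large enough in terms of $n$ and $\delta$, then $K_i(\xi)$ is $(\delta,l)$-thin for every $\xi\in\mathcal P$ and $i\in I$.
\end{lemma}
\begin{proof}
We may assume $\delta<1$. If $K_i(\xi)$ is not thin, it contains points $x_1,\dots,x_d$, each at distance at least $\delta$ from the span of the previous ones. By the Cauchy--Binet formula, there is $j$ with $|\det(\pi_jx_1,\dots,\pi_jx_d)|\geq\delta^d/\sqrt J$. Let $\bar x$ be the mean of $x_1,\dots,x_d$. Then the convex cone generated by $\pi_jx_1,\dots,\pi_jx_d$ contains the ball of radius $r=r(n,\delta)\in(0,1)$ about $\pi_j\bar x$.

Let $\Lambda\supset\Lambda'$ be the cones of the ancestors of $i$ of depths $j-1$ and $j$. The cone $\Lambda'$ contains $x_1,\dots,x_d$, and it is the intersection of $\Lambda$ with the $\pi_j$-preimage of a convex cone. Therefore
\begin{equation*}
    \bar x+(\Lambda\cap r\B)\subset\Lambda'\cap2\B ,
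\end{equation*}
and $|\Lambda'\cap\Sp^n|\geq(r/2)^{n+1}|\Lambda\cap\Sp^n|$. On the other hand, the definition of $\mathcal P$ gives $|\Lambda'\cap\Sp^n|\leq(4/q)|\Lambda\cap\Sp^n|$. This is impossible for large $q$.
\end{proof}

\subsection{Placing the centers}

\begin{proof}[Proof of \Cref{thm:partition}]
Let $L\neq0$ be the linking number. We choose an odd prime $q$ that does not divide $L$ and is so large that \Cref{lem:thinness} applies, both as stated and with $k$ and $l$ interchanged. Let $(\mathcal P_0,G_0,I_0,\eu_0)$ be the objects constructed above, and let $(\mathcal P_1,G_1,I_1,\eu_1)$ be those obtained after the interchange.

\step{1} The linking classes. Let $Z_j\subset\B$ be the cone over $C_j$ with vertex $0$, so that $Z_0\cap Z_1=\{0\}$. Linking with the two cycles defines classes in $H^l(\Sp^n\setminus C_0)$ and $H^k(\Sp^n\setminus C_1)$. Their coboundaries are the classes
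\begin{equation*}
    u_0\in H^{l+1}(\B,\B\setminus Z_0)
    \quad\text{and}\quad
    u_1\in H^{k+1}(\B,\B\setminus Z_1)
\end{equation*}
dual to the cones over the cycles. The intersection number of these cones is $\pm L$. Hence
\begin{equation}\label{eq:link}
    u_0\smile u_1\neq0\quad\text{in $H^{n+1}(\B,\B\setminus\{0\})$.}
\end{equation}

\step{2} The M\"obius family. Choose $r>0$, depending only on $\varrho$, so that no ball $B(x,r)$ with $x\in\Sp^n$ meets both $Z_0$ and $Z_1$. For $|p|<1$, let $\varphi_p$ be the hyperbolic translation of the ball that takes $0$ to $p$ along a diameter, acting on $\Sp^n$. Write $\hat p=p/|p|$. There is $r_0<1$, depending only on $r$, such that
\begin{equation}\label{eq:hemisphere}
    \varphi_p(\{x\in\Sp^n\colon\langle x,\hat p\rangle\geq0\})\subset B(\hat p,r)
    \quad\text{when $|p|=r_0$.}
\end{equation}
We set $\mathcal M=\{\varphi_p\colon|p|\leq r_0\}$. We extend this family to maps $\psi_p\colon\Sp^n\to\B$, $p\in\B$, by setting $\psi_p=\varphi_p$ for $|p|\leq r_0$ and
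\begin{equation*}
    \psi_p=\frac{1-|p|}{1-r_0}\,\varphi_{r_0\hat p}+\frac{|p|-r_0}{1-r_0}\,\hat p
    \quad\text{for $r_0\leq|p|\leq1$.}
\end{equation*}
In particular, $\psi_p$ is the constant map $p$ when $|p|=1$.

\step{3} Existence of a solution. By \Cref{lem:center}, the map
\begin{align*}
    \Theta&\colon\B\times\mathcal P_0\times\mathcal P_1\to\B^{I_0}\times\B^{I_1},\\
    \Theta(p,\xi_0,\xi_1)&=\Big(\big(\psi_p(b_{\epsilon_0}(K_i(\xi_0)))\big)_{i\in I_0},\ \big(\psi_p(b_{\epsilon_1}(K_i(\xi_1)))\big)_{i\in I_1}\Big)
\end{align*}
is continuous and $(G_0\times G_1)$-equivariant. We claim that its image meets $Z\coloneqq Z_0^{I_0}\times Z_1^{I_1}$.

For $|p|=1$, the map $\Theta$ agrees with the diagonal map $\Delta(p,\xi_0,\xi_1)=(p,\dots,p)$, and it avoids $Z$. We may therefore pull back $P(u_0)\times P(u_1)$ under either map to
\begin{equation*}
    H^*(\B,\partial\B)\otimes H^*(\mathcal P_0/G_0)\otimes H^*(\mathcal P_1/G_1).
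\end{equation*}
The linear homotopy from $\Theta$ to $\Delta$ is equivariant and stationary for $|p|=1$, so the two pullbacks agree. We compute the pullback under $\Delta$ by (P2). The group $H^i(\B,\partial\B)$ vanishes for $i>n+1=(l+1)+(k+1)$, so only the product of the leading terms survives. The result is
\begin{equation*}
    \pm(u_0\smile u_1)\otimes\eu_0^{l+1}\otimes\eu_1^{k+1},
\end{equation*}
which is nonzero by \eqref{eq:link} and \Cref{lem:euler}. If $\Theta$ avoided $Z$, its pullback would be zero. Hence there is $(p,\xi_0,\xi_1)$ with $\Theta(p,\xi_0,\xi_1)\in Z$.

\step{4} The solution is M\"obius. Suppose that $|p|\geq r_0$. Each of the two partitions has a cell containing $\hat p$. By \Cref{lem:center}, the center $b$ of such a cell satisfies $\langle b,\hat p\rangle\geq0$. Then $\psi_p(b)\in B(\hat p,r)$ by \eqref{eq:hemisphere} and convexity. So $B(\hat p,r)$ meets both $Z_0$ and $Z_1$, contrary to the choice of $r$.

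Thus $|p|<r_0$ and $\psi_p=\varphi_p\in\mathcal M$. This map takes values in $\Sp^n$, and $Z_j\cap\Sp^n=C_j$. The partitions given by $\xi_0$ and $\xi_1$ have the required properties.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Given a Sobolev function $w\colon\Sp^n\to[0,1]$, we denote
\begin{equation*}
    \alpha_w\coloneqq t^{-1}(Tw)
    \quad\text{and}\quad
    \sigma_w\coloneqq|\nabla(W\circ\alpha_w)|=a(\alpha_w)^{1/n}\,T|\nabla w| .
\end{equation*}
The last equality holds because $W\circ t^{-1}$ is $C^1$, with derivative $(a\circ t^{-1})^{1/n}$.

\begin{proposition}\label{prop:deficit}
Let $E_0,E_1$ be $(k,l)$-linked. There is a compact set $\mathcal M$ of M\"obius transformations such that every admissible $w$ satisfies
\begin{equation*}
    \int_{\Sp^n}|\nabla w|^n\geq c_{k,l}+T^{-n}\min_{\varphi\in\mathcal M}\int_{\Sp^n}D(\alpha_{w\circ\varphi},\sigma_{w\circ\varphi}).
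\end{equation*}
\end{proposition}
\begin{proof}
We take $\mathcal M$ from \Cref{thm:partition} for $\varrho=\dist(E_0,E_1)/2$. Given $w$, we choose polyhedral cycles with nonzero linking number whose supports $C_j$ lie in the interior of $\{w=j\}$ and satisfy $\dist(C_0,C_1)\geq\varrho$. For $\varphi\in\mathcal M$, write $\alpha=\alpha_{w\circ\varphi}$ and $\sigma=\sigma_{w\circ\varphi}$, and consider the continuous functions
\begin{align*}
    F_\varphi&\coloneqq a(\alpha)\,T^n|\nabla(w\circ\varphi)|^n-X(\alpha)-D(\alpha,\sigma),\\
    \widetilde F_\varphi&\coloneqq\widetilde a(\tfrac\pi2-\alpha)\,T^n|\nabla(w\circ\varphi)|^n-\widetilde X(\tfrac\pi2-\alpha).
\end{align*}
If $\varphi(b)\in C_0$, then $\alpha$ vanishes near $b$. By \Cref{prop:needle}, applied along the geodesics from $b$, the pair $(F_\varphi,b)$ is $\mu$-positive. Next, $\frac\pi2-\alpha=\widetilde t^{\,-1}(T(1-w\circ\varphi))$ by \Cref{lem:sum}. So the same argument, with $k$ and $l$ interchanged, shows that $(\widetilde F_\varphi,b)$ is $\widetilde\mu$-positive whenever $\varphi(b)\in C_1$. Both families of pairs are compact.

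Fix $\eta>0$. \Cref{prop:thin} provides $\epsilon_0$ and $\epsilon_1$ for the two families, and a common $\delta$. We apply \Cref{thm:partition} with these parameters and sum over the cells of each partition. This gives a single $\varphi\in\mathcal M$ with
\begin{equation*}
    \int_{\Sp^n}F_\varphi\geq-\eta|\Sp^n|
    \quad\text{and}\quad
    \int_{\Sp^n}\widetilde F_\varphi\geq-\eta|\Sp^n| .
\end{equation*}
We add the two inequalities. By \Cref{lem:sum}, \eqref{eq:volume} and the conformal invariance of the energy,
\begin{equation*}
    T^n\int_{\Sp^n}|\nabla w|^n\geq T\,|\Sp^k||\Sp^l|+\int_{\Sp^n}D(\alpha,\sigma)-2\eta|\Sp^n| .
\end{equation*}
The claim follows by letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
The inequality is immediate from \Cref{prop:deficit}. The spheres $\Sp^k$ and $\Sp^l$ are linked, so the upper bound from \Cref{sec:prelim} gives $\capa(\Sp^k,\Sp^l)=c_{k,l}$. Suppose now that $E_0$ and $E_1$ are connected and that $\capa(E_0,E_1)=c_{k,l}$.

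\step{1} After a M\"obius transformation, $\dist(E_0,E_1)\geq\pi/2$ in the spherical distance.

Let $(w_j)$ be a minimizing sequence. By the uniform convexity of $L^n$, a subsequence converges in $W^{1,n}$ to a function $w$. Let $\varphi_j\in\mathcal M$ attain the minimum in \Cref{prop:deficit} for $w_j$. We may assume that $\varphi_j$ converge, and, after moving the sets by a M\"obius transformation, that the limit is the identity. Then $w_j\circ\varphi_j\to w$ in $W^{1,n}$.

Since $D$ is bounded and continuous, we conclude that $D(\alpha_w,\sigma_w)=0$ almost everywhere. This means that $\sigma_w=W'(\alpha_w)$, that is, $|\nabla\alpha_w|=1$, almost everywhere on $\{0<\alpha_w<\pi/2\}$. On the rest of the sphere, $\nabla\alpha_w=0$ almost everywhere. Hence $\alpha_w$ has a $1$-Lipschitz representative.

A subsequence of $(w_j)$ converges to the continuous representative of $w$ outside a set of zero $n$-capacity, and such a set has Hausdorff dimension zero \cite[Chapters 2 and 4]{HKM93}. The sets $E_0$ and $E_1$ are nondegenerate continua, so the complement of this set is dense in each of them. Therefore $\alpha_w=0$ on $E_0$ and $\alpha_w=\pi/2$ on $E_1$, which proves the claim.

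\step{2} Let $\Lambda_j$ be the closed convex cone generated by $E_j$. By Step (1), $\langle x,y\rangle\leq0$ for $x\in\Lambda_0$ and $y\in\Lambda_1$.

Suppose that $\Lambda_0$ is not a linear subspace, and choose $x_0\in\Lambda_0\cap\Sp^n$ with $-x_0\notin\Lambda_0$. The geodesic contraction to $x_0$ preserves $\Lambda_0\cap\Sp^n$, so it contracts a small neighbourhood of $E_0$ away from $E_1$. This contradicts the linking. Hence $\Lambda_0$, and likewise $\Lambda_1$, is a subspace, and the two are orthogonal.

The linking also requires $H_k(\Lambda_0\cap\Sp^n)\neq0$ and $H_l(\Lambda_1\cap\Sp^n)\neq0$. So the subspaces have dimensions $k+1$ and $l+1$. Finally, $E_j=\Lambda_j\cap\Sp^n$, since a proper compact subset of a sphere is contractible within that sphere. An orthogonal map now takes $(E_0,E_1)$ onto $(\Sp^k,\Sp^l)$.
\end{proof}

\begin{proof}[Proof of \Cref{cor:hopf}]
We may assume that $f$ is smooth, since it is a uniform and $W^{1,n}$ limit of smooth maps into $\Sp^m$. Let $k=l=m-1$. For almost every $v\in\Sp^m$, both $v$ and $-v$ are regular values. Their fibers are then cycles whose linking number is the Hopf invariant, up to sign. We test the capacity of the fibers with $T^{-1}t(\vartheta_v\circ f)$, where $\vartheta_v=\frac12\dist(\cdot,v)$. \Cref{thm:main} gives
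\begin{equation*}
    c_{k,l}\leq(2T)^{-n}\int_{\Sp^n}\mu(\vartheta_v\circ f)^{-n/N}|df|^n .
\end{equation*}
For fixed $y\in\Sp^m$ and uniformly distributed $v$, the angle $\vartheta_v(y)$ has density $\mu/\int\mu$. So the mean of $\mu(\vartheta_v(y))^{-n/N}$ is $T/\int\mu$. By \eqref{eq:volume}, $c_{k,l}=|\Sp^n|\,T^{1-n}/\int\mu$, and averaging over $v$ proves the inequality. The Hopf fibrations satisfy $|df|\equiv2$.
\end{proof}

\begin{proof}[Proof of \Cref{cor:qr}]
Let $w$ be admissible for $(f^{-1}E_0,f^{-1}E_1)$, and let $w_*(y)$ be the mean of $w$ over $f^{-1}(y)$, counted with multiplicity. Then $w_*$ is a continuous $W^{1,n}$-function that equals $j$ on $E_j$. By Martio's estimate \cite{Mar70}, see also \cite[Chapter II]{Ric93},
\begin{equation*}
    \deg f\int_{\Sp^n}|\nabla w_*|^n\leq K_I(f)\int_{\Sp^n}|\nabla w|^n .
\end{equation*}
The first claim follows from \Cref{thm:main}. The second follows from the monotonicity of capacity and $\capa(\Sp^k,\Sp^l)=c_{k,l}$.
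\end{proof}

\end{document}
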